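\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{corC}{Corollary 3}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Syp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\Ric}{Ric}
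\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Almost nonnegative curvature on Milnor's generator of $bP_{8k}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\equiv 7 \bmod 8$ Milnor's generator of the
group $bP_{n+1}$ of exotic spheres has metrics of almost nonnegative sectional
and positive Ricci curvature. This was known for $n=7$ and $n=15$. The same holds
for all elements of $bP_{n+1}$ whose order is a power of two, and for the entire
group in dimensions $23$, $39$, $47$ and $63$.
\end{abstract}

\maketitle

\section{Introduction}

This paper puts almost nonnegatively curved metrics on the basic exotic sphere
of each dimension $n\equiv 7\bmod 8$. A closed manifold is \emph{almost
nonnegatively curved} if for every $\eta>0$ it carries a metric of diameter at
most $1$ and sectional curvature at least $-\eta$. The homotopy $n$-spheres that
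bound parallelizable manifolds form a finite cyclic group $bP_{n+1}$ \cite{km}.
For $n\equiv 3\bmod 4$, $n\ge 7$, it is generated by the boundary $\Sigma^n$ of
Milnor's $E_8$-plumbing, and a homotopy sphere that bounds a parallelizable
manifold of signature $8r$ is the multiple $r\Sigma^n$. Up to orientation,
$\Sigma^n$ is the link of the singularity
$z_0^5+z_1^3+z_2^2+\dots+z_{(n+1)/2}^2=0$ \cite{brieskorn}.

In 1997 Wraith \cite{wraith} found metrics of positive Ricci curvature on all
elements of $bP_{n+1}$. Whether they are all almost nonnegatively curved is an
open problem. For $n\equiv 1\bmod 4$ only the Kervaire sphere is at stake, and
Schwachh\"ofer and Tuschmann \cite{st} gave a positive answer by means of its
cohomogeneity one action. The exotic spheres that are sphere bundles over spheres
are covered by a theorem of Fukaya and Yamaguchi \cite{fy}; they occur in
dimensions $7$ and $15$. In 2015 Searle and Wilhelm \cite{sw} settled all of
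$bP_8$ and $bP_{16}$, using actions of $\SO(3)$ and $\Gtwo$ that come from the
quaternions and the octonions. In dimension $7$ there are even metrics of
nonnegative curvature \cite{gm,gz,gks}. Recent preprints construct positive
curvature on certain exotic spheres, first in low dimensions \cite{dhz,cdz} and
then in most dimensions $n\equiv3\bmod 4$ \cite{gg}; see the last paper for an
account of this development. These results do not reach the generator in high
dimensions; in dimension $11$, for example, they give the even multiples of
$\Sigma^{11}$. As far as we know, no odd multiple of $\Sigma^n$ was known to be
almost nonnegatively curved for any $n>15$.

\begin{thmA}
For every $n\equiv 7\bmod 8$ the sphere $\Sigma^n$ is almost nonnegatively
curved, and the metrics can be chosen to have positive Ricci curvature.
\end{thmA}

The construction starts with two odd integers $d$ and $e$ such that
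\begin{equation}\label{de}
  d^2\equiv e^2 \bmod 480, \qquad\text{and we put}\qquad
  r=\frac{8d^2+7e^2-15}{120}.
\end{equation}
Let $E$ and $E'$ be the oriented Euclidean vector bundles of rank $4$ over
$\Sph^4$ with Euler numbers $1$ and $e$ and with first Pontryagin numbers $2d$
and $-2d$. The unit sphere bundle $K$ of $E$ is one of Milnor's homotopy
$7$-spheres. The bundle $E$ does not extend over the disk $D^5$, but $E\oplus E'$
does. We take the product $D^5\times D^8$ and flatten the fibers $D^8$ in the
directions of $E'$ as we approach $\partial D^5$. The result is a domain
$X\subset\R^{13}$ whose boundary has an edge along $K$. It can be described by an
inequality $\Phi\ge0$, where $\Phi$ takes values in the quaternionic Hermitian
$2\times2$ matrices. For $k\ge2$ we set
\begin{equation}\label{defM}
  M=\bigl\{(z,x)\in X\times\H^{k\times 2}\;\big\vert\; x^{\ast}x=\Phi(z)\bigr\}.
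\end{equation}
The group $\Syp(k)$ acts on $M$ by multiplying $x$ from the left. The orbit
space is $X$ and the fixed point set is $K$.

\begin{thmB}
The manifold $M$ is diffeomorphic to $r\Sigma^{8k+7}$. It is almost
nonnegatively curved, and the metrics can be chosen to have positive Ricci
curvature.
\end{thmB}

For $d=e=3$ we have $r=1$. Theorem\,1 thus follows from Theorem\,2 if $n\ge23$,
and it is contained in \cite[Theorem D]{sw} if $n=7$ or $n=15$. Other values of
$d$ and $e$ give much more of the group.

\begin{corC}
Let $n\equiv7\bmod 8$ and let $\beta$ be the odd part of the order of
$bP_{n+1}$. The conclusion of Theorem\,1 holds
\begin{enumerate}
\item for every element of $bP_{n+1}$ whose order is a power of two;
\item for $m\Sigma^n$ whenever $8m+1$ is prime to $\beta$ and, in case $7$
divides $\beta$, a square modulo $7$;
\item for every element of $bP_{n+1}$ if $\beta$ is squarefree and prime to $7$.
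This is the case for $n=23,39,47,63$.
\end{enumerate}
\end{corC}

We do not solve the problem for all of $bP_{n+1}$ in all dimensions. In
particular, our method says nothing about $n\equiv 3\bmod 8$; see
section\,\ref{group}.

\smallskip

Equation \eqref{defM} is the pull-back construction from the theory of biaxial
and multiaxial actions of Bredon, Davis and Hsiang \cite{bredon,davis,dh}, where
the relation between the signatures attached to a sphere and to its fixed point
set also originates. To identify the edge of $X$ as a knot we use Takase's
formula for the Haefliger invariant \cite{takase1,takase2}. To pass from $X$ to
$M$ we use the lifting theorem of Searle and Wilhelm \cite{sw}. The new step
lies in between: the orbit space $X$ collapses to a round hemisphere with almost
nonnegative curvature, although it contains an exotic sphere as an edge.

\section{A domain with a knotted edge}\label{domain}

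Quaternionic scalars act from the right. We write $\Herm(L)$ for the Hermitian
endomorphisms of a quaternionic plane $L$, and $\Herm_0(L)$ for the traceless
ones. The operator norm makes $\Herm_0(L)$ a Euclidean $5$-space. An element
$\rho+\varphi$ with $\rho\in\R$ and $\varphi\in\Herm_0(L)$ has the eigenvalues
$\rho\pm\abs{\varphi}$ and the determinant $\rho^2-\abs{\varphi}^2$.

Oriented bundles of rank $4$ over $\Sph^4$ are classified by their Euler and
Pontryagin numbers, subject to the condition that the latter is twice the former
modulo $4$. Hence $E$ and $E'$ exist. Their sum has $p_1=0$ and is trivial. We
fix an isometric identification $E\oplus E'=\Sph^4\times\R^8$. Since
$\mathrm{Spin}(4)=\Syp(1)\times\Syp(1)$, there are Hermitian quaternionic line
bundles $L_1,L_2$ over $\Sph^4$ with $E'=\Hom_{\H}(L_2,L_1)$. Put
$L=L_1\oplus L_2$.

For $(y,v)\in\R^5\times\R^8$ let $\alpha=1-\abs{y}^2$. If $y\ne0$, let
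$s=y/\abs{y}$ and write $v=u+w$ with $u\in E_s$ and $w\in E'_s$. Choose a smooth
function $h$ on $[0,1]$ that is positive on $(0,1]$, equal to $1$ near $1$, and
satisfies $h(\alpha)=\alpha$ for $\alpha\le\frac12$. Define
\begin{gather*}
  X=\bigl\{(y,v)\;\big\vert\;\abs{y}\le1,\ \abs{u}\le 1,\
    \abs{w}^2\le h(\alpha)(1-\abs{u}^2)\bigr\}.
\end{gather*}
Near $y=0$ the condition on $v$ is just $\abs{v}\le1$. The domain $X$ is compact
and contractible. The substitution $w=\sqrt{h(\alpha)}\,u'$, $v'=u+u'$ gives a
diffeomorphism
\begin{equation}\label{product}
  X\cap\{\alpha>0\}\to \Int D^5\times D^8,\qquad (y,v)\mapsto (y,v').
\end{equation}
In the region $\alpha\le\frac12$ the domain is given by $\Psi\ge0$, where
\begin{gather*}
  \Psi(y,v)=\begin{pmatrix}\alpha & w\\ w^{\ast} & 1-\abs{u}^2\end{pmatrix}
  \in\Herm(L_s).
\end{gather*}
The zero set of $\Psi$ is the unit sphere bundle $K$ of $E$. It is a homotopy
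$7$-sphere because $E$ has Euler number $1$. Away from $K$ the boundary
$\partial X$ is a smooth hypersurface, and for $\alpha\le\frac12$ the
differential of $\det\Psi$ does not vanish along it.

Write $\Psi=\rho_0+\Psi_0$ with $\Psi_0$ traceless, and let
$\kappa(y,v)=(s,u/\abs{u})\in K$. Then $(\kappa,\rho_0,\Psi_0)$ identifies a
neighborhood of $K$ in $\R^{13}$ with a neighborhood of the zero section in the
pull-back of $\R\oplus\Herm_0(L)$ to $K$. In these coordinates
$X=\{\rho_0\ge\abs{\Psi_0}\}$.

Choose a vector field $\xi$ near $\partial X$ that equals
$\partial/\partial\rho_0$ near $K$ and points strictly inwards along
$\partial X\smallsetminus K$. Its flow lines in a small neighborhood of
$\partial X$ meet $\partial X$ exactly once. They form a smooth closed
$12$-manifold $S$, which we identify with $\partial X$ as a topological space.
Let $p$ be the projection from this neighborhood to $S$. Near $K$ we have
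$p=(\kappa,\Psi_0)$. The interior of $X$ is diffeomorphic to $\R^{13}$, so $S$
is a homotopy sphere. There are no exotic $12$-spheres \cite{km}, and hence
$(S,K)$ is a knot in $\Sph^{12}$.

This knot has an evident Seifert surface, namely the disk bundle
\begin{gather*}
  V=X\cap\{\alpha=0\}=D(E).
\end{gather*}
Near $K$ it consists of one ray in each fiber of $\Herm_0(L)$, so $V$ is a
smooth submanifold of $S$ with boundary $K$. Near the interior of $V$ the
boundary of $X$ is the graph $\alpha=\abs{w}^2/(1-\abs{u}^2)$. Thus the normal
bundle $\nu$ of $V$ in $S$ is the pull-back of $E'$. We orient $V$ so that its
intersection form is $\langle1\rangle$. Then
\begin{equation}\label{numbers}
  \sign V=1,\qquad p_1^2[V]=4d^2,\qquad e(\nu)^2[V]=e^2 .
\end{equation}

We will replace $V$ by a framed Seifert surface. This uses three known facts.
First, a homotopy $7$-sphere that bounds a spin manifold $V'$ is standard if and
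only if $p_1^2[V']-4\sign V'$ is divisible by $896$ \cite{ek}. Second, the
oriented knots of homotopy $7$-spheres in $\Sph^{12}$ form a group under
connected sum, in which the inverse is obtained by reversing orientations
\cite{levine}. The third fact is the following.

\begin{thm}[Haefliger \cite{haefliger1,haefliger2}, Takase \cite{takase1,takase2}]
\label{takase}
Isotopy classes of embeddings $\Sph^7\to\Sph^{12}$ are classified by an integer.
Suppose that the image of an embedding bounds a compact oriented submanifold
$V'$ with normal bundle $\nu$, and let $\widehat V'$ be $V'$ closed up by a disk.
Then this integer is
\begin{gather*}
  \pm\tfrac1{24}\bigl(\bar p_2+3\,e(\nu)^2\bigr)[\widehat V'],
\end{gather*}
where $\bar p_2=p_1^2-p_2$ is the second normal Pontryagin class of
$\widehat V'$. It vanishes precisely for the trivial knot.
\end{thm}

\begin{lem}\label{seifert}
The knot $K\subset S$ bounds a compact $3$-connected submanifold $P\subset S$
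with trivial normal bundle whose intersection form is unimodular and has
signature $\pm8r$.
\end{lem}

\begin{proof}
Write $e^2-d^2=480\ell$. Then $8r=d^2-1+224\ell$, so $r$ is an integer, and
$r\ge0$ by \eqref{de}. If $r=0$, let $P\subset\Sph^{12}$ be a disk. Otherwise
let $P\subset\Sph^9\subset\Sph^{12}$ be the Milnor fiber of
$z_0^{6r-1}+z_1^3+z_2^2+z_3^2+z_4^2$. It is $3$-connected, its normal bundle is
trivial, its boundary is a homotopy sphere, and it can be oriented so that its
signature is $8r$ \cite{brieskorn}.

Let $V'$ be the boundary connected sum of $V$ and $P$ inside $S\,\#\,\Sph^{12}$.
By \eqref{numbers} we have $\sign V'=1+8r$, $p_1^2[V']=4d^2$ and
$e(\nu)^2[V']=e^2$. Hence
\begin{gather*}
  p_1^2[V']-4\sign V'=4(d^2-1-8r)=-896\ell,
\end{gather*}
and $\partial V'$ is the standard sphere. The signature theorem gives
$7p_2[\widehat V']=45\sign V'+p_1^2[V']$. Therefore
\begin{gather*}
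  \bigl(\bar p_2+3\,e(\nu)^2\bigr)[\widehat V']
  =\tfrac37\bigl(8d^2+7e^2-15(1+8r)\bigr)=0 .
\end{gather*}
By Theorem\,\ref{takase} the knot $\partial V'=K\,\#\,\partial P$ is trivial. So
$(S,K)$ is the inverse of $(\Sph^{12},\partial P)$, and the two pairs are
diffeomorphic.
\end{proof}

\section{Biaxial actions over the domain}\label{biaxial}

In this section we construct the function $\Phi$ and determine the
diffeomorphism type of $M$.

\begin{lem}\label{Phi}
There is a smooth map $\Phi=\rho+\varphi$ from a neighborhood of $X$ to
$\Herm(\H^2)=\R\oplus\Herm_0(\H^2)$ with $X=\{\Phi\ge0\}$ and with the following
properties.
\begin{itemize}
\item[(a)] Near $K$, the map $\Phi$ is the matrix of $\Psi$ in an orthonormal
frame of the pull-back of $L$.
\item[(b)] $\Phi$ is positive definite on $\Int X$. Along
$\partial X\smallsetminus K$ it has rank one, and the differential of $\det\Phi$
does not vanish.
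\item[(c)] The map $\varphi$ is a submersion along $Z=X\cap\varphi^{-1}(0)$, and
$Z$ is a smooth manifold with boundary $K$ that is homeomorphic to $P$.
\end{itemize}
\end{lem}

\begin{proof}
Identify $\Herm_0(\H^2)$ with $\R\times\R^4$ and let $\mathbf e=(1,0)$. Extend
$P$ to a slightly larger open manifold $P^+\subset S$ with a tubular
neighborhood $P^+\times\R^4$. Let $\lambda$ be a function on $P^+$ with regular
value $0$ and $P=\{\lambda\ge0\}$. The map $(q,\omega)\mapsto(\lambda(q),\omega)$
is defined near $P$, and off $P$ it avoids the closed ray through $\mathbf e$.
The complement of this ray is contractible. Hence we obtain a smooth map
$\varphi_S:S\to\Herm_0(\H^2)$ that agrees with the given one near $P$ and for
which $P$ is the full preimage of the ray.

Near $K$ both $\varphi_S$ and $\Psi_0$ define tubular neighborhoods of $K$ in
$S$. After an isotopy of $S$ that fixes $K$, we may assume that near $K$ the map
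$\varphi_S$ is $\Psi_0$ followed by a fiberwise linear isometry from
$\Herm_0(L)$ to $\Herm_0(\H^2)$. Changing the sign of the last coordinate if
necessary, we may assume that this isometry preserves the natural orientations.
Since $K$ is simply connected and $\Syp(2)\to\SO(5)$ is a covering, the isometry
is induced by an orthonormal frame of $L$ over $K$.

The flow lines of $\xi$ form a collar of $\partial X$ in $X$. In the interior of
this collar choose a smooth copy of $S\times[0,1]$ whose intervals lie on the
flow lines, with $S\times\{0\}$ on the side of $\partial X$. Fix
$c>\max\abs{\varphi_S}$. Let $\tau:[0,1]\to[0,c]$ be smooth and nondecreasing,
equal to $0$ near $0$ and to $c$ on $[\frac12,1]$, with $\tau'>0$ wherever
$0<\tau<c$. Let $\psi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$
and to $0$ near $1$. We put $\varphi=\varphi_S\circ p$ near $\partial X$ and up
to $S\times\{0\}$,
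\begin{gather*}
  \varphi(q,t)=\psi(t)\varphi_S(q)-\tau(t)\mathbf e\qquad\text{on }S\times[0,1],
\end{gather*}
and $\varphi=-c\,\mathbf e$ on the rest of $X$. The zero set in $X$ consists of a
collar of $K$ and of a graph over the interior of $P$. It is cut out
transversally because $\varphi_S$ is a submersion along $P$. This proves (c).

It remains to choose $\rho$. Near $K$ take $\rho_0$. Near a point of
$\partial X\smallsetminus K$, where $\varphi\neq0$, take $\abs{\varphi}$ plus a
defining function of $\partial X$ that is positive inside. Near an interior
point take a large constant. Patch these together by a partition of unity that
uses only the first choice near $K$. Then $\rho-\abs{\varphi}$ is positive
inside $X$, zero on $\partial X$ and negative just outside, and it vanishes to
first order along $\partial X\smallsetminus K$. This gives (a) and (b).
\end{proof}

Let $k\ge2$ and $G=\Syp(k)$. For $x\in\H^{k\times2}$ write
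$x^{\ast}x=\frac12\abs{x}^2+F(x)$ with $F(x)$ traceless. Define $M$ by
\eqref{defM} and let
\begin{gather*}
  W=\bigl\{(z,x)\;\big\vert\;F(x)=\varphi(z),\ \abs{x}^2\le2\rho(z)\bigr\}.
\end{gather*}
On $W$ we have $\Phi(z)\ge x^{\ast}x\ge0$, so $z\in X$ and $W$ is compact.

\begin{lem}\label{smooth}
$W$ is a smooth stably parallelizable manifold of dimension $8k+8$ with boundary
$M$. The manifold $M$ is simply connected. The action of $G$ on $M$ is effective
and has simply connected principal orbits.
\end{lem}

\begin{proof}
A Hermitian matrix $c$ is orthogonal to the image of the differential of
$x\mapsto x^{\ast}x$ if and only if $xc=0$. A nonzero traceless $c$ is
invertible, so $F$ is a submersion away from $0$. Together with (c) this shows
that $F(x)-\varphi(z)$ is a submersion along $W$.

The map $x^{\ast}x-\Phi(z)$ is a submersion along $M$. Indeed, suppose that
$c\ne0$ is orthogonal to the image of its differential. Then $xc=0$, so the
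image of $c$ lies in the kernel of $\Phi(z)$ and $z\in\partial X$. For $z\in K$
this contradicts the fact that $\Phi$ is a submersion along $K$. For
$z\notin K$ the matrix $c$ is a multiple of the projection to the kernel line.
Then $\langle c,d\Phi\rangle$ is a nonzero multiple of $d\det\Phi$, which
contradicts (b).

Hence $W$ is a manifold with boundary $M$ and with trivial normal bundle in
Euclidean space. The points of $M$ over $\partial X$ form two submanifolds of
codimensions $4k-4$ and $8k$. The map $(z,x)\mapsto(z,x\,\Phi(z)^{-1/2})$
identifies their complement with $\Int X\times\Syp(k)/\Syp(k-2)$. The remaining
assertions follow.
\end{proof}

\begin{lem}\label{homology}
There are isomorphisms $\tilde H^{i}(W;\Z)\cong\tilde H^{i-4k}(Z;\Z)$.
\end{lem}

\begin{proof}
Let $\sigma_1\ge\sigma_2$ be the singular values of $x$. Replacing $\sigma_j$ by
$(\sigma_j^2-t\sigma_2^2)^{1/2}$, $0\le t\le1$, in the singular value
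decomposition leaves $F(x)$ unchanged. This deformation retracts $W$ onto
\begin{gather*}
  W'=\bigl\{(z,x)\;\big\vert\;z\in X,\
    x^{\ast}x=\abs{\varphi(z)}+\varphi(z)\bigr\}.
\end{gather*}
The compact space $C=\{(z,tx)\mid(z,x)\in W',\ 0\le t\le1\}$ retracts onto $X$
and is contractible. The difference $C\smallsetminus W'$ is an open disk bundle
over $X\smallsetminus Z$. It lies in the oriented bundle of rank $4k$ of all
homomorphisms from the positive eigenline of $\varphi$ to $\H^k$. In \v Cech
cohomology the Thom isomorphism gives
\begin{gather*}
  \tilde H^i(W')\cong H_c^{i+1}(C\smallsetminus W')
  \cong H_c^{i+1-4k}(X\smallsetminus Z)\cong\tilde H^{i-4k}(Z).\qedhere
\end{gather*}
\end{proof}

\begin{prop}\label{type}
With a suitable orientation $M$ is diffeomorphic to $r\Sigma^{8k+7}$.
\end{prop}

\begin{proof}
All coefficients are integers. By Lemma\,\ref{homology} the reduced cohomology
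of $W$ is free and concentrated in degree $4k+4$. By duality $H^{\ast}(W,M)$ is
free and concentrated in the degrees $4k+4$ and $8k+8$. Likewise
$H^{\ast}(Z,K)$ is free and concentrated in the degrees $4$ and $8$.

Let the circle $T$ act on $x$ by left multiplication with unit complex numbers.
The fixed point set in $W$ is $Z$, its normal bundle is $Z\times\C^{4k}$, and
the action is free elsewhere. Write $H^{\ast}(BT)=\Z[t]$. The restriction map
\begin{gather*}
  H_T^{\ast}(W,M)\to H_T^{\ast}(Z,K)=H^{\ast}(Z,K)[t]
\end{gather*}
becomes an isomorphism when $t$ is inverted. This holds integrally because the
action is free off $Z$.

Since the cohomology of $(W,M)$ lies in even degrees, $H_T^{\ast}(W,M)$ is a
free $\Z[t]$-module. A basis consists of lifts $a_i$ of a basis of
$H^{4k+4}(W,M)$ and of the equivariant Thom class $\omega$ of an interior fixed
point. Orient $W$ so that $\omega$ restricts to $t^{4k}\omega_Z$, where
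$\omega_Z$ is the orientation class of $(Z,K)$. For degree reasons $a_i$
restricts to
\begin{gather*}
  t^{2k}c_i+m_i\,t^{2k-2}\omega_Z,\qquad c_i\in H^4(Z,K),\quad m_i\in\Z .
\end{gather*}
By localization the $c_i$ form a basis of $H^4(Z,K)$. Now write
\begin{gather*}
  a_ia_j=\lambda_{ij}\,\omega+t^{2k+2}\sum\nolimits_l n_{ijl}\,a_l .
\end{gather*}
The matrix $(\lambda_{ij})$ is the intersection form of $W$. The left hand side
restricts to $t^{4k}c_ic_j$. Comparing the components in $H^4(Z,K)[t]$ gives
$n_{ijl}=0$, and then $c_ic_j=\lambda_{ij}\omega_Z$.

Thus $W$ and $Z$ have isomorphic intersection forms. By Lemma\,\ref{seifert}
this form is unimodular of signature $\pm8r$. It follows that $M$ is a homology
sphere, and a homotopy sphere by Lemma\,\ref{smooth}. The connected stably
parallelizable manifold $W$ has nonempty boundary and is therefore
parallelizable. This proves the claim \cite{km}.
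\end{proof}

The next lemma will allow us to build metrics on $M$ from local models.

\begin{lem}\label{local}
Let $\Phi_1$ be a smooth map to $\Herm(\H^2)$ that is defined near a point of
$X\smallsetminus K$ and has property {\rm(b)}. Then this point has a
neighborhood $O$ in $X$ such that the parts of $M$ and of
$\{x^{\ast}x=\Phi_1(z)\}$ over $O$ are $G$-equivariantly diffeomorphic by a map
that covers the identity of $O$.
\end{lem}

\begin{proof}
By the Gram--Schmidt process $\Phi$ and $\Phi_1$ are locally congruent to
$\diag(1,\lambda)$ and $\diag(1,\lambda_1)$. Here $\lambda$ and $\lambda_1$ are
positive on $\Int X$ and vanish to first order along $\partial X$. Their
quotient is smooth and positive. Hence $\Phi_1=g^{\ast}\Phi g$ for a smooth
function $g$ with invertible matrices as values, and $(z,x)\mapsto(z,xg(z))$ is
the required map.
\end{proof}

\section{Collapsing the orbit space}\label{collapse}

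We will now equip $X$ with metrics that satisfy the hypotheses of the following
lifting theorem, and use them to prove Theorem\,2.

\begin{thm}[Searle and Wilhelm {\cite[Theorems A, B and C]{sw}}]\label{lift}
Let a compact connected Lie group $G$ act smoothly and effectively on a closed
manifold $M$, and let the principal orbits have finite fundamental group.
Suppose that there is a sequence of invariant metrics on $M$ such that the orbit
spaces have uniformly bounded diameter, Alexandrov curvature at least $-1/i$,
and $\Ric\ge1$ on their regular parts. Then $M$ carries a family of metrics that
is almost nonnegatively curved and has positive Ricci curvature.
\end{thm}

We write $\curv(\sv,\sw)=\langle R(\sv,\sw)\sw,\sv\rangle$. It will be convenient
to describe a metric by its dual metric on covectors. For $Q=0$ the next lemma is
a special case of the collapse of fiber bundles in \cite[Theorem 0.18]{fy}. We
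need a version in which the fibers are slightly perturbed.

\begin{lem}\label{shrink}
Let $B$ be a compact Riemannian manifold, possibly with boundary. Let $Y\to B$
be the unit sphere bundle of a Euclidean vector bundle of rank at least $3$ with
a metric connection. Let $Q$ be a smooth nonnegative quadratic form on the dual
of the vertical bundle. Give $Y$ the metric for which $Y\to B$ is a Riemannian
submersion with the given horizontal spaces, and for which the dual metric of
the fibers is
\begin{gather*}
  \varepsilon^{-2}g_1^{\ast}+Q,
\end{gather*}
where $g_1$ is the round metric of radius $1$. Then there is a constant $C$ such
that for all small $\varepsilon$
\begin{gather*}
  \curv(\sv,\sw)\ge\curv_B(\sv_h,\sw_h)+\abs{\sv_f\wedge\sw_f}^2
    -C\varepsilon\abs{\sv\wedge\sw}^2 .
\end{gather*}
Here the subscripts $h$ and $f$ denote horizontal and vertical parts.
\end{lem}

\begin{proof}
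Cover $Y$ by finitely many compact sets with frames $H_i,U_j$, where the $H_i$
are horizontal lifts of an orthonormal frame of $B$ and the $U_j$ are vertical
and orthonormal for $g_1$. The fields $H_i$ and
$U_j^{\varepsilon}=\varepsilon^{-1}(1+\varepsilon^2Q)^{1/2}U_j$ are orthonormal
for the given metric. In this frame the components of O'Neill's tensor
$\mathcal A$ are $\varepsilon$ times functions that are bounded with all
derivatives, uniformly in $\varepsilon$. Those of the tensor $\mathcal T$ are
$\varepsilon^2$ times such functions, because parallel transport preserves
$g_1$. By the Koszul formula a covariant derivative along $H_i$ preserves these
orders, and one along $U_j^{\varepsilon}$ loses at most a factor
$\varepsilon^{-1}$. So $\mathcal A$, $\mathcal T$, $\nabla\mathcal T$ and the
horizontal derivatives of $\mathcal A$ are $O(\varepsilon)$, while the vertical
derivatives of $\mathcal A$ are $O(1)$. The fibers have sectional curvature
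$\varepsilon^{-2}+O(1)$.

O'Neill's equations \cite{oneill} now show the following. Up to
$O(\varepsilon)$, the purely horizontal and the purely vertical components of
the curvature tensor are those of $B$ and of the fiber. The components with one
or three vertical entries are $O(\varepsilon)$. Those with two vertical entries
are $O(1)$. Finally, the curvature of a plane spanned by a horizontal and a
vertical vector is $O(\varepsilon)$, since its formula does not involve
$\nabla\mathcal A$.

Under a change of basis of the plane both sides of the inequality are multiplied
by the same positive factor. We may therefore assume that $\sv,\sw$ are
orthonormal and that $\sv_f\perp\sw_f$. Put
$\mu=\abs{\sv_f}\abs{\sw_f}=\abs{\sv_f\wedge\sw_f}$. In the expansion of
$\curv(\sv,\sw)$, the terms with two vertical entries are the two mixed
curvatures $\curv(\sv_h,\sw_f)$ and $\curv(\sv_f,\sw_h)$, and terms that contain
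both $\sv_f$ and $\sw_f$. Hence, for some constant $C_1$,
\begin{gather*}
  \curv(\sv,\sw)\ge\curv_B(\sv_h,\sw_h)+(\varepsilon^{-2}-C_1)\mu^2
    -C_1\mu-C_1\varepsilon .
\end{gather*}
Since $C_1\mu\le\frac12\varepsilon^{-2}\mu^2+\frac12C_1^2\varepsilon^2$, the
lemma follows.
\end{proof}

We use two models, one near the edge and one away from it. Fix metric
connections on $E$, $L_1$ and $L_2$, the last two quaternionic, and give $E'$
the induced connection. Let $0<\varepsilon\le\delta\le1$.

The first model lies over the region $\alpha\le\frac12$. Consider the round tube
\begin{gather*}
  A=\bigl\{(y,a)\in\R^5\times\H^k\;\big\vert\;\abs{y}^2+\abs{a}^2=1,\
    \abs{a}^2\le\tfrac12\bigr\}
\end{gather*}
with the projection $s=y/\abs{y}$ to $\Sph^4$. Let $\widehat N\to A$ be the fiber
product of the unit sphere bundles of
\begin{gather*}
  s^{\ast}L_1\qquad\text{and}\qquad s^{\ast}\bigl(E\oplus\Hom_{\H}(L_2,\H^k)\bigr).
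\end{gather*}
We denote its points by $(y,a,f,u,b)$, where $f$ is a unit vector in $L_1$ and
$\abs{u}^2+\abs{b}^2=1$. Give $\widehat N$ the connection metric for the pulled
back connections in which the two spheres have the radii $\delta$ and
$\varepsilon$. The group $G\times\Syp(1)$ acts isometrically by
\begin{gather*}
  (g,q)\cdot(y,a,f,u,b)=(y,\,ga\bar q,\,f\bar q,\,u,\,gb).
\end{gather*}
The factor $\Syp(1)$ acts freely. Let $N$ be the quotient by this factor, with
the submersion metric. Regard $f$ as an isometry $\H\to L_1$, and put
$x=(af^{-1},b)\in\Hom_{\H}(L,\H^k)$ and $w=fa^{\ast}b\in E'$. Then
$x^{\ast}x=\Psi(y,u+w)$, and
\begin{gather*}
  N=\bigl\{(z,x)\;\big\vert\;z\in X,\ \alpha\le\tfrac12,\
    x^{\ast}x=\Psi(z)\bigr\}.
\end{gather*}
In particular, $N/G=X\cap\{\alpha\le\frac12\}$.

The second model lies over the region $\alpha>0$. We regard $D^5$ as the round
hemisphere of radius $1$ by means of $y\mapsto(y,\sqrt{\alpha})$. Choose a metric
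connection on the trivial bundle $D^5\times\R^8$ that for $\alpha\le\frac12$ is
the pull-back of the connection on $E\oplus E'$. Adding trivial summands, we
obtain connection metrics with fibers of radius $\varepsilon$ on
\begin{gather*}
  Y=\Int D^5\times\Sph(\R^8\oplus\R)\qquad\text{and}\qquad
  \widetilde Y=\Int D^5\times\Sph(\R^8\oplus\H^{k-1}).
\end{gather*}
Let $\Z_2$ act on $Y$ by reflection of the last coordinate $u''$. By
\eqref{product} we have $Y/\Z_2=X\cap\{\alpha>0\}$. Give
$N'=G\times_{\Syp(k-1)}\widetilde Y$ the metric induced by the product with a
biinvariant metric on $G$. Then $N'/G=\widetilde Y/\Syp(k-1)$ is isometric to
$Y/\Z_2$, and as a $G$-manifold
\begin{gather*}
  N'=\bigl\{(z,x)\;\big\vert\;z\in X,\ \alpha>0,\
    x^{\ast}x=\diag(1,1-\abs{v'}^2)\bigr\}.
\end{gather*}

\begin{lem}\label{compare}
Over $0<\alpha\le\frac12$, the dual metric of $N/G$ is the sum of the dual metric
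of $Y/\Z_2$ and a vertical term $Q_\delta$. This term does not depend on
$\varepsilon$, and it lifts to a smooth, nonnegative, $\Z_2$-invariant quadratic
form on $Y$.
\end{lem}

\begin{proof}
Put $\hat a=a/\abs{a}$. An invariant function on $\widehat N$ is a function of
$y$, $u$ and $u'=f\hat a^{\ast}b$. The component of $b$ orthogonal to $\hat a$
has length $\abs{u''}$. We compute the squared norm of the differential of such a
function as a sum over three orthogonal groups of directions.

Along the horizontal lift of a curve in $A$ with constant $\hat a$, the vectors
$u$ and $u'$ are parallel. These directions contribute the horizontal part of
the dual metric of $Y$. The directions tangent to the sphere of radius
$\varepsilon$ contribute its vertical part.

The remaining directions move $\hat a$ in a sphere of radius $\sqrt\alpha$, or
$f$ in a sphere of radius $\delta$. They leave $y$ and $u$ fixed. Moving $\hat a$
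orthogonally to $\hat a\H$ contributes
$\alpha^{-1}\sum_i(u''\partial_{u'_i})^2$ in the coordinates $(y,u,u')$. On $Y$
the vector field $u''\partial_{u'_i}$ is the infinitesimal rotation $R_i$ of the
$(u'_i,u'')$-plane. Moving $\hat a$ inside $\hat a\H$, or moving $f$, rotates
$u'$. Let $J_1,J_2,J_3$ be the corresponding vector fields
$u'\mapsto f\iota f^{-1}u'$, where $\iota$ runs through the three imaginary
units. Altogether
\begin{gather*}
  Q_\delta=\alpha^{-1}\sum_{i=1}^4R_i^2
    +\bigl(\alpha^{-1}+\delta^{-2}\bigr)\sum_{j=1}^3J_j^2 ,
\end{gather*}
which has the stated properties.
\end{proof}

Fix a smooth function $\chi(\alpha)$ with values in $[0,1]$ that equals $1$ for
$\alpha\le\frac14$ and $0$ for $\alpha\ge\frac13$. Let $Y_\chi$ be $Y$ with the
metric obtained by adding $\chi Q_\delta$ to the dual metric. Define a metric
$g_{\delta,\varepsilon}$ on $X$ to be that of $N/G$ for $\alpha<\frac14$ and that
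of $Y_\chi/\Z_2$ for $\alpha>0$. By Lemma\,\ref{compare} the two definitions
agree on the overlap.

\begin{lem}\label{upstairs}
There is a smooth $G$-invariant metric on $M$ whose orbit space is
$(X,g_{\delta,\varepsilon})$.
\end{lem}

\begin{proof}
By Lemma\,\ref{Phi}(a) and Lemma\,\ref{local}, the manifold $M$ is locally over
$X$ equivariantly diffeomorphic to $N$ where $\alpha<\frac12$, and to $N'$ where
$\alpha>0$. These diffeomorphisms cover the identity of $X$. Over a small open
set of $X$ let $\gamma$ and $\gamma'$ be the dual metrics transported from $N$
and $N'$, and form $\chi\gamma+(1-\chi)\gamma'$. Each of the two is defined
wherever its coefficient is nonzero. Patch these local dual metrics together by
a partition of unity that is pulled back from $\R^{13}$.

On the regular part of an orbit space, the dual metric is given by evaluating
the dual metric upstairs on differentials of invariant functions. This operation
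is linear. Hence each local dual metric induces $g_{\delta,\varepsilon}$ on the
interior of $X$, and so does the patched one. The distance on an orbit space is
the completion of the length metric of its regular part, so the lemma follows.
\end{proof}

\begin{prop}\label{estimate}
The diameter of $(X,g_{\delta,\varepsilon})$ is bounded independently of $\delta$
and $\varepsilon$. For every $\eta>0$ there are $\delta$ and $\varepsilon$ such
that $(X,g_{\delta,\varepsilon})$ has Alexandrov curvature at least $-\eta$ and
satisfies $\Ric\ge\frac13-12\eta$ on $\Int X$.
\end{prop}

\begin{proof}
The dual metrics increase when $\delta$ and $\varepsilon$ decrease. So the
diameter is at most that of $g_{1,1}$.

Write a tangent vector of $\widehat N$ as $\sv=(\sv_0,\sv_1,\sv_2)$, with
components tangent to $A$ and to the spheres of radius $\delta$ and
$\varepsilon$. We apply Lemma\,\ref{shrink} three times. First we apply it to the
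sphere bundle of $s^{\ast}L_1$ over $A$, and fix a small $\delta$. Then we apply
it to $\widehat N$ over this sphere bundle, and to $Y_\chi$ over the compact cap
$\alpha\ge\frac18$, and choose a small $\varepsilon\le\delta$. Both $A$ and the
cap have constant curvature $1$. For orthonormal $\sv,\sw$ we obtain
\begin{align}
  \curv(\sv,\sw)&\ge\abs{\sv_0\wedge\sw_0}^2+\abs{\sv_2\wedge\sw_2}^2-\eta
    &&\text{on }\widehat N,\label{onN}\\
  \curv(\sv,\sw)&\ge\abs{\sv_h\wedge\sw_h}^2+\abs{\sv_f\wedge\sw_f}^2-\eta
    &&\text{on }Y_\chi\cap\{\alpha\ge\tfrac18\}.\label{onY}
\end{align}
Thus $X$ is locally the quotient of a manifold of curvature at least $-\eta$ by a
compact group of isometries. It has Alexandrov curvature at least $-\eta$
locally, and hence globally \cite{bgp}.

For the Ricci bound it now suffices to show that each unit tangent vector $\sv$
of $\Int X$ lies in a plane of curvature at least $\frac13-\eta$. Suppose first
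that $\alpha\ge\frac18$. One of $\abs{\sv_h}^2$ and $\abs{\sv_f}^2$ is at least
$\frac12$. Choose $\sw\perp\sv$ horizontal or vertical accordingly, and apply
\eqref{onY}.

If $\alpha<\frac18$, lift $\sv$ to a vector of $\widehat N$ that is orthogonal to
the $G\times\Syp(1)$-orbit. For a unit imaginary quaternion $\iota$ consider the
Killing field of $(\hat a\iota\hat a^{\ast},\iota)$. At the given point its
component along $A$ vanishes. Its second component has length $\delta$ and, for
suitable $\iota$, is parallel to $\sv_1$. Its third component has length at most
$\varepsilon$. Since $\sv$ is orthogonal to this field, we get
$\delta\abs{\sv_1}\le\varepsilon\abs{\sv_2}$, and so
$\abs{\sv_1}\le\abs{\sv_2}$. Hence one of $\abs{\sv_0}^2$ and $\abs{\sv_2}^2$ is
at least $\frac13$.

The vectors $(\sw_0,0,0)$ with $\sw_0=(\dot y,0)$, $\dot y\perp y$, are
orthogonal to the orbit and form a space of dimension $4$. The vectors
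$(0,0,\sw_2)$ with $\sw_2=(\dot u,0)$, $\dot u\perp u$, are also orthogonal to
the orbit and form a space of dimension at least $3$. Choose a unit vector
$\sw\perp\sv$ in the first space if $\abs{\sv_0}^2\ge\frac13$, and in the second
space otherwise. Then $\curv(\sv,\sw)\ge\frac13-\eta$ by \eqref{onN}, and by
O'Neill's formula the same holds in $X$.
\end{proof}

\begin{proof}[Proof of Theorem\,2]
The first assertion is Proposition\,\ref{type}. Take a sequence $\eta\to0$ in
Proposition\,\ref{estimate}, so that eventually $\Ric\ge\frac14$ on $\Int X$.
Multiply the corresponding metrics of Lemma\,\ref{upstairs} by $\frac14$. In view
of Lemma\,\ref{smooth}, all hypotheses of Theorem\,\ref{lift} are satisfied.
\end{proof}

\section{Comparison to the full group $bP_{n+1}$}\label{group}

In this section we study which elements of $bP_{n+1}$ arise in Theorem\,2 and
prove Corollary\,3. Let $n=8k+7$. The order of $bP_{n+1}$ is $2^a\beta$, where
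$a\ge2$ and $\beta$ is the product of $2^{4k+3}-1$ and the absolute value of the
numerator of $B_{4k+4}/(8k+8)$ \cite{km}. Here $B_2=\frac16$, $B_4=-\frac1{30}$,
\dots\ are the Bernoulli numbers. We have $2^{4k+3}-1\equiv7\bmod15$, and by the
theorem of von Staudt and Clausen $15$ divides the denominator of $B_{4k+4}$. So
$\beta$ is prime to $30$.

\begin{lem}\label{congruence}
If the congruence $8x^2+7y^2\equiv15(8m+1)\bmod\beta$ has a solution, then there
are $d$ and $e$ as in \eqref{de} with $r\equiv m\bmod 2^a\beta$.
\end{lem}

\begin{proof}
Choose an odd $d_0$ with $d_0^2\equiv8m+1\bmod2^{a+3}$. By the Chinese remainder
theorem there are $d$ and $e$ with
\begin{gather*}
  d\equiv e\equiv d_0\bmod 2^{a+3},\qquad d\equiv e\equiv1\bmod15,\qquad
  (d,e)\equiv(x,y)\bmod\beta .
\end{gather*}
Then $d^2\equiv e^2\bmod480$, and $120r=8d^2+7e^2-15$ is congruent to $120m$
modulo $2^{a+3}\beta$.
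\end{proof}

\begin{proof}[Proof of Corollary\,3]
For $n=7$ and $n=15$ the whole group is covered by \cite[Theorem D]{sw}. For
$n\ge23$ we use Theorem\,2 and Lemma\,\ref{congruence}. In case (1) we have
$m\equiv0\bmod\beta$ and take $x=y=1$.

For a prime $q\ne2,7$ the form $8x^2+7y^2$ is nondegenerate modulo $q$ and
therefore represents every residue. By Hensel's lemma it represents every unit
modulo any power of $q$. Modulo a power of $7$ it represents every unit that is a
square modulo $7$, and $15\equiv1\bmod7$. This proves (2) and the first
assertion of (3). The last assertion follows from the prime factorizations
\begin{align*}
  n&=23: & \beta&=23\cdot89\cdot691,\\
  n&=39: & \beta&=524287\cdot283\cdot617,\\
  n&=47: & \beta&=47\cdot178481\cdot103\cdot2294797,\\
  n&=63: & \beta&=(2^{31}-1)\cdot37\cdot683\cdot305065927 .\qedhere
\end{align*}
\end{proof}

\begin{rem}
The prime $7$ enters through the fixed point set. By \eqref{de} we have
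$8r+1\equiv d^2\bmod7$. So if $7$ divides $\beta$, the spheres $m\Sigma^n$ with
$m\equiv\pm2\bmod7$ do not occur in Theorem\,2 with either orientation.
\end{rem}

\begin{rem}
To reach the dimensions $n\equiv3\bmod8$ one would like to replace $\Syp(k)$ by
$\mathrm U(k)$. Then $E'$ would have rank $2$ and would be trivial over
$\Sph^4$. Triviality of $E\oplus E'$ would force $w_4(E)=0$, which is impossible
for a bundle with Euler number $1$.
\end{rem}

\begin{quest}
Is $\Sigma^n$ almost nonnegatively curved for $n\equiv3\bmod8$, in particular
for $n=11$?
\end{quest}

\end{document}
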